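\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cO}{\mathcal{O}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\labelenumi}{{\rm(\roman{enumi})}}

\begin{document}

\title{Finite time blow-up for the defocusing Hartree equation\\ with radial data in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract:} We prove that, in every sufficiently large dimension $d$, the defocusing Hartree equation with Coulomb kernel, $iu_t+\Delta u=(|x|^{2-d}*|u|^2)u$, has solutions which blow up in finite time from smooth, compactly supported, spherically symmetric data. The blow-up is asymptotically self-similar. It takes place although the self-consistent force points away from the singularity at all times.

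\vskip0.4cm
\noindent{\bf R\'esum\'e:} En toute dimension assez grande, nous construisons des solutions radiales de l'\'equation de Hartree d\'efocalisante \`a noyau coulombien qui explosent en temps fini \`a partir de donn\'ees r\'eguli\`eres \`a support compact. L'explosion est asymptotiquement auto-similaire.

\section{Introduction}

This paper concerns the defocusing Hartree equation with Coulomb kernel:
\begin{equation}\label{har}
\left\{\begin{aligned}
iu_t+\Delta u&=F(u):=(\Gamma*|u|^2)u, &&\text{in }\R\times\R^d,\\
u(0)&=u_0, &&\text{in }\R^d,
\end{aligned}\right.
\end{equation}
where $d\geq5$ and $\Gamma(x)=|x|^{2-d}/((d-2)|\mathbb S^{d-1}|)$ is the fundamental solution of $-\Delta$. The constant in $\Gamma$ can be removed by multiplying $u$ by a positive number. Equation \eqref{har} is also called the repulsive Schr\"odinger--Poisson equation. It is the mean-field model for a gas of equally charged bosons.

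\begin{definition}
A function $u:I\times\R^d\to\C$ on an interval $I\ni0$ is a smooth solution of \eqref{har} if $u\in C(I;H^m(\R^d))$ for every $m\geq0$ and
\begin{equation}\label{duh}
u(t)=e^{it\Delta}u_0-i\int_0^te^{i(t-t')\Delta}F(u(t'))\,dt',\qquad t\in I.
\end{equation}
It blows up in finite time if $\sup I<\infty$ and it has no smooth continuation beyond $\sup I$.
\end{definition}

The Cauchy problem for Hartree equations was studied systematically by C. Miao, G. Xu and L. Zhao \cite{MXZ1}. We need only the following standard facts, whose proof is recalled in Section 2.

\begin{theorem}[Local well-posedness]\label{lwp}
Every $u_0\in\bigcap_mH^m(\R^d)$ generates a unique smooth solution of \eqref{har} on a maximal open interval $I$. Moreover:\\
$\bigstar$ (Conservation laws) The mass $\int|u|^2dx$ and the energy
$\frac12\int|\nabla u|^2dx+\frac14\int(\Gamma*|u|^2)|u|^2dx$ are constant on $I$.\\
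$\bigstar$ (Blowup criterion) If $\sup I<\infty$, then $\|u(t)\|_{\dot H^{d/2-1}}$ is unbounded as $t\to\sup I$.\\
$\bigstar$ (Spherical symmetry) Radial data give radial solutions.
\end{theorem}

The basic question about the defocusing Hartree equation with kernel $|x|^{-\gamma}$ is whether repulsion makes large solutions global and asymptotically free. The critical Sobolev exponent is $s_c=\frac\gamma2-1$, and the answer is positive from the mass-critical to the energy-critical case. For $\gamma=2$, Miao, Xu and Zhao \cite{MXZ} proved this for radial $L^2$ data, and Z. Ma, C. Miao, M. Rosenzweig and J. Zheng \cite{MMRZ} have recently removed the symmetry assumption. Scattering in the energy space is due to J. Ginibre and G. Velo \cite{GV} and K. Nakanishi \cite{Nak} for $2<\gamma<\min(4,d)$, and to Miao, Xu and Zhao \cite{MXZ2,MXZ3} for $\gamma=4<d$.

When $\gamma>4$, the mass and the energy are both supercritical. For \eqref{har} we have $s_c=\frac d2-2$, so this happens when $d\geq7$. To our knowledge, no smooth finite energy solution of a defocusing Hartree equation was known to blow up. We show that global regularity fails.

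\begin{theorem}\label{main}
There is $d_0$ such that, for every $d\geq d_0$, some radial $u_0\in C_c^\infty(\R^d)$ generates a smooth solution of \eqref{har} which blows up at time $t=1$. Moreover, there are $\omega\in\R$, $c>0$ and a smooth radial function $Q$ with $|Q(y)|\sim\langle y\rangle^{-2}$ such that
\begin{equation}\label{asym}
\sup_{y\in\R^d}\big|(1-t)^{1+i\omega}u(t,\sqrt{1-t}\,y)-Q(y)\big|\lesssim(1-t)^c,\qquad0\leq t<1.
\end{equation}
In particular, $(1-t)|u(t,0)|\to|Q(0)|>0$ and $\|u(t)\|_{\dot H^{s_c}}\to\infty$ as $t\to1$.
\end{theorem}

By the scaling $u\mapsto\lambda^2u(\lambda^2t,\lambda x)$, the mass and the energy of such solutions can be arbitrarily small. The threshold $d_0$ comes from a compactness argument and we have not estimated it. We do not know whether \eqref{har} blows up in every dimension $d\geq7$, and we do not treat other kernels.

For defocusing equations with local nonlinearity, supercritical blow-up is known. T. Tao \cite{Tao} obtained it for a Schr\"odinger system. F. Merle, P. Rapha\"el, I. Rodnianski and J. Szeftel \cite{MRRS} obtained it for the scalar Schr\"odinger equation, starting from imploding solutions of the compressible Euler equations. See \cite{BCGS,OAI} for recent constructions, and \cite{SWZ} for the wave equation. A local defocusing nonlinearity pushes mass inward wherever the density increases with $|x|$. No such force is available in \eqref{har}. By Newton's theorem, every radial solution satisfies
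$$-\partial_r(\Gamma*|u|^2)=\frac1{|\mathbb S^{d-1}|\,r^{d-1}}\int_{|x|\leq r}|u|^2dx\geq0 .$$
Thus $|x(t)|$ is convex along every classical trajectory in this field, and the inward speed of a particle never increases. Theorem \ref{main} therefore needs a different mechanism. To describe it we introduce self-similar profiles.

\begin{definition}[Profile]\label{def-prof}
A profile is a pair $(Q,\omega)$, with $\omega\in\R$ and $Q:\R^d\to\C$ smooth and radial, such that
\begin{equation}\label{prof}
\Delta Q+\tfrac i2\,y\cdot\nabla Q+(i-\omega)Q=VQ,\qquad V=\Gamma*|Q|^2,
\end{equation}
and
\begin{equation}\label{symb}
|Q(y)|\sim\langle y\rangle^{-2},\qquad|\nabla^jQ(y)|+|\nabla^jV(y)|\lesssim_j\langle y\rangle^{-2-j}\quad\text{for all }j\geq0 .
\end{equation}
\end{definition}

Equation \eqref{prof} says that $(1-t)^{-1-i\omega}Q(x/\sqrt{1-t})$ solves \eqref{har}. This solution has infinite mass. Theorem \ref{main} follows from the next two results.

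\begin{theorem}[Reduction to profiles]\label{red}
Let $d\geq5$ and let $(Q,\omega)$ be a profile. Then the conclusion of Theorem \ref{main} holds in dimension $d$, with this $Q$ and $\omega$.
\end{theorem}

\begin{theorem}[Existence of profiles]\label{exist}
For every $J\geq1$ there is $d_J$ such that, for all $d\geq d_J$, there are at least $J$ distinct profiles with $Q(0)>0$. They can be chosen so that $Q(0)\log d\to2\pi$ as $d\to\infty$.
\end{theorem}

Theorem \ref{red} is proved by truncating the profile and correcting finitely many unstable directions. This scheme is known; compare \cite{MRRS,Li,BCGS}. The main difficulty lies in Theorem \ref{exist}. A radial solution of \eqref{prof} is expected to carry a tail of the type $|y|^{2-d}e^{-i|y|^2/4}$. This is an incoming wave which focuses at $t=1$ by itself, and it belongs to no $\dot H^m$ with $m\geq s_c$. Condition \eqref{symb} requires its amplitude to vanish exactly.

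We explain how this is achieved. Put $\delta=\sqrt{2/d}$ and $\sigma=|y|^2/(2d)$. The radial Laplacian is then $\delta^2\sigma\partial_\sigma^2+\partial_\sigma$, so \eqref{prof} is a singular perturbation of a first order system, which can be solved explicitly. The amplitude of the tail is invisible at every order in $\delta$. It is decided near the complex turning points $\sigma=\pm i$. In the variable $z=(\sigma-i)/\delta$, the function $W=\frac i2(\omega+V)$ will converge to a solution of
\begin{equation}\label{inner}
W''+zW'+W^2=0 .
\end{equation}
The two real parameters $Q(0)$ and $\omega$ merge into one complex parameter $\zeta$, which labels the solutions
$$w_\zeta(z):=\frac1{\log z-\zeta}$$
of $zw'+w^2=0$. The absence of the tail corresponds to the following condition.

\begin{definition}\label{def-Z}
We denote by $\cZ$ the set of $\zeta\in\C$ for which \eqref{inner} has a holomorphic solution in some half-plane $\Re z>R$ satisfying there
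\begin{equation}\label{Wasym}
W-w_\zeta=O(|z|^{-2}),\qquad(W-w_\zeta)'=O(|z|^{-3}).
\end{equation}
\end{definition}

\begin{theorem}[The limiting equation]\label{zeros}
The set $\cZ$ is infinite and discrete. If $\zeta\in\cZ$, then the corresponding solution satisfies $(W-w_\zeta)^{(j)}=O(|z|^{-2-j})$ in a right half-plane for every $j\geq0$.
\end{theorem}

The idea of selecting parameters through an equation near a complex turning point comes from asymptotics beyond all orders, see \cite{CDHPP,KS}. Two points are specific to our problem. First, complex conjugation disappears in the limit $d\to\infty$, so $\cZ$ is the zero set of an entire function, and its points persist for large $d$ by a winding number argument. Second, this function need not be computed. It decays outside a narrow sector and grows at most doubly exponentially, and these two upper bounds force it to have zeros. No numerical computation is used.

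Section 2 collects some standard estimates. In Section 3 we prove stability up to finitely many directions and deduce Theorem \ref{red}. Section 4 proves Theorem \ref{zeros}. Section 5 contains linear estimates in a complex sector which are uniform in the dimension. In Section 6 we use them to prove Theorem \ref{exist}.

\section{Preliminaries}

\subsection{Notation}
The notation $X\lesssim Y$ means $X\leq CY$, and $X\sim Y$ means $X\lesssim Y\lesssim X$. We set $\langle y\rangle=(1+|y|^2)^{1/2}$. In Sections 1--3 the constants may depend on $d$ and on the profile. In Sections 4--6 they are absolute unless we say otherwise. Logarithms, powers and $\arctan$ take their principal values.

\subsection{Basic harmonic analysis}
We use Hardy's inequality $\||x-x_0|^{-a}f\|_2\lesssim\|f\|_{\dot H^a}$ for $0\leq a<d/2$, the embedding $\dot H^{d/2-1}\subset L^d$, and the Hardy--Littlewood--Sobolev inequality $\|\Gamma*f\|_{2d/(d-2)}\lesssim\|f\|_{2d/(d+2)}$. We also use the product rule
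$$\|\nabla^m(fg)\|_r\lesssim\|\nabla^mf\|_{p_1}\|g\|_{q_1}+\|f\|_{p_2}\|\nabla^mg\|_{q_2},\qquad\frac1r=\frac1{p_j}+\frac1{q_j},$$
which for integers $m\geq0$ follows from the H\"older and Gagliardo--Nirenberg inequalities.

\begin{lemma}[Trilinear estimate]\label{tri}
For every integer $m\geq0$ and $f_1,f_2,f_3\in C_c^\infty(\R^d)$,
$$\big\|(\Gamma*(f_1\bar f_2))f_3\big\|_{\dot H^m}\lesssim_m\sum_{j=1}^3\|f_j\|_{\dot H^m}\prod_{l\neq j}\|f_l\|_{\dot H^{d/2-1}} .$$
\end{lemma}
\begin{proof}
Let $U=\Gamma*(f_1\bar f_2)$. Hardy's inequality gives $\|U\|_\infty\lesssim\|f_1\|_{\dot H^{d/2-1}}\|f_2\|_{\dot H^{d/2-1}}$. Moreover,
\begin{align*}
\|\nabla^mU\|_{\frac{2d}{d-2}}&\lesssim\|\nabla^m(f_1\bar f_2)\|_{\frac{2d}{d+2}}\lesssim\|\nabla^mf_1\|_2\|f_2\|_d+\|f_1\|_d\|\nabla^mf_2\|_2,\\
\|\nabla^m(Uf_3)\|_2&\lesssim\|\nabla^mU\|_{\frac{2d}{d-2}}\|f_3\|_d+\|U\|_\infty\|\nabla^mf_3\|_2 .
\end{align*}
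The lemma follows from these three bounds.
\end{proof}

Let $k=\lfloor d/2\rfloor-1$, so that $\frac d2-\frac32\leq k\leq\frac d2-1$ and $k+2>\frac d2$. Let $\cH$ be the completion of $C_c^\infty(\R^d;\C)$ in the norm
$$\|v\|_\cH^2=\|\nabla^kv\|_2^2+\|\nabla^{k+2}v\|_2^2,$$
regarded as a real Hilbert space. It embeds into $\dot H^{d/2-1}$, $L^\infty$ and $H^{k+2}_{\rm loc}$. By Hardy's inequality and interpolation,
\begin{equation}\label{hardy}
\|\langle y\rangle^{j-l}\nabla^jv\|_2\lesssim\|v\|_\cH,\qquad l\in\{k,k+2\},\quad0\leq j\leq l .
\end{equation}

By Lemma \ref{tri} and density, $F$ is the diagonal of a bounded real trilinear map on $\cH$, and on $H^m$ for each integer $m\geq k+2$. So Picard iteration solves \eqref{duh} locally and uniquely in each of these spaces. Gronwall's inequality gives
\begin{equation}\label{persist}
\|u(t)\|_{H^m}\leq\|u_0\|_{H^m}\exp\Big(C_m\Big|\int_0^t\|u(t')\|_{\dot H^{d/2-1}}^2dt'\Big|\Big),
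\end{equation}
so the lifespan does not depend on $m$ and the blowup criterion holds. The conservation laws follow by differentiation, and spherical symmetry follows from uniqueness. This proves Theorem \ref{lwp}. Uniqueness in $\cH$ and \eqref{persist} also give the following.

\begin{lemma}[Persistence of regularity]\label{reg}
If $u\in C([0,1);\cH)$ satisfies \eqref{duh} and $u_0\in C_c^\infty(\R^d)$, then $u$ is a smooth solution on $[0,1)$.
\end{lemma}

\subsection{Basic complex analysis}
The following facts are classical, see \cite[Chapter V]{Tit}. The last one is the Schwarz lemma transferred to a half-plane.

\begin{lemma}\label{cx}
\begin{enumerate}
\item (Phragm\'en--Lindel\"of) Let $f$ be holomorphic in a sector of opening $\alpha\leq\pi$ and continuous on its closure. If $|f(z)|\leq Ce^{C|z|^b}$ for some $0<b<\pi/\alpha$, then $|f|$ is bounded by its supremum on the boundary.
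\item (Borel--Carath\'eodory) If $f$ is entire, then $\max_{|z|=r}|f|\leq2\max_{|z|=2r}\Re f+3|f(0)|$.
\item If $f$ is holomorphic and $\Re f$ is bounded above in $\Re z>0$, then $|f(z)|\leq C_f|1+z|^2/\Re z$.
\end{enumerate}
\end{lemma}

\section{Stability and reduction to profiles}

Fix a profile $(Q,\omega)$. Let $\chi\in C_c^\infty(\R^d)$ be radial and equal to $1$ near the origin. Since $2(k+2)>d$, the bounds \eqref{symb} show that $Q\in\cH$ and
\begin{equation}\label{cut}
\|\chi(\cdot/N)Q-Q\|_\cH\to0\qquad\text{as }N\to\infty .
\end{equation}
For the same reason $y\cdot\nabla Q$ and $\Delta Q$ belong to $\cH$. We write
\begin{equation}\label{simvar}
u(t,x)=(1-t)^{-1-i\omega}\big(Q+v(s)\big)(y),\qquad s=-\log(1-t),\quad y=\frac x{\sqrt{1-t}} .
\end{equation}
In these variables the free evolution becomes the strongly continuous semigroup
$$(T_0(s)f)(y)=e^{-(1+i\omega)s}\big(e^{i(1-e^{-s})\Delta}f\big)(e^{-s/2}y),$$
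with generator $\mathcal L_0=i\Delta-\frac12y\cdot\nabla-(1+i\omega)$. We have
$\|\nabla^lT_0(s)f\|_2=e^{-\frac s2(l+2-\frac d2)}\|\nabla^lf\|_2$, and so
$\|T_0(s)\|_{\cH\to\cH}\leq e^{-s/4}$.

By \eqref{prof}, $\mathcal L_0Q=iF(Q)$. Hence $u\in C([0,1);\cH)$ satisfies \eqref{duh} if and only if $v\in C([0,\infty);\cH)$ is a mild solution of
\begin{equation}\label{veq}
v_s=(\mathcal L_0+B)v+\mathcal R(v),\qquad Bv=-iVv-2iQ\,\big(\Gamma*\Re(\bar Qv)\big).
\end{equation}
Here $\mathcal R$ collects the quadratic and cubic terms. By Lemma \ref{tri}, $B$ is bounded on $\cH$, and on the unit ball of $\cH$ we have
\begin{equation}\label{Rest}
\mathcal R(0)=0,\qquad\|\mathcal R(v)-\mathcal R(\tilde v)\|_\cH\lesssim(\|v\|_\cH+\|\tilde v\|_\cH)\|v-\tilde v\|_\cH .
\end{equation}
Let $T(s)$ be the semigroup generated by $\mathcal L_0+B$.

\begin{lemma}[Linear dichotomy]\label{dich}
There are $c>0$ and a bounded projection $P$ of finite rank, commuting with $T(s)$, such that $T(s)$ extends to a group on the range of $P$ and
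$$\|T(s)(1-P)\|\lesssim e^{-cs},\qquad\|T(-s)P\|\lesssim e^{cs},\qquad s\geq0 .$$
\end{lemma}
\begin{proof}
We first show that $B=B_0+K$ with $B_0$ bounded and skew-adjoint and $K$ compact. For $l\in\{k,k+2\}$, regard $D_l=\nabla^l$ and $C_l=-i[\nabla^l,V]$ as maps from $\cH$ to $L^2$. Since $\sum_lD_l^*D_l$ is the identity,
$$-iV=\sum_lD_l^*(-iV)D_l+\sum_lD_l^*C_l .$$
The first sum is skew-adjoint. By \eqref{symb},
$$|C_lv|\lesssim\langle y\rangle^{-2}\sum_{j<l}\langle y\rangle^{j-l}|\nabla^jv|,$$
so $C_l$ is compact by \eqref{hardy} and Rellich's theorem. By Lemma \ref{tri} and \eqref{cut}, the nonlocal part of $B$ is the norm limit of the operators obtained by replacing $Q$ with $\chi(\cdot/N)Q$. By elliptic regularity, each of these maps $\cH$ boundedly into the $H^{k+4}$ functions supported in a fixed ball. So the nonlocal part is compact too.

By the bounded perturbation and Lumer--Phillips theorems \cite{EN}, $\mathcal L_0+B_0$ generates a semigroup $T_1$ with $\|T_1(s)\|\leq e^{-s/4}$. In the formula
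$$T(1)v-T_1(1)v=\int_0^1T_1(1-s)KT(s)v\,ds,$$
the integrand stays in a fixed compact set when $\|v\|_\cH\leq1$. Thus $T(1)-T_1(1)$ is compact. By the analytic Fredholm theorem, the spectrum of the complexification of $T(1)$ outside the closed disc of radius $e^{-1/4}$ consists of isolated eigenvalues of finite algebraic multiplicity.

Choose $0<c<\frac14$ so that the circle of radius $e^{-c}$ misses the spectrum, and let $P$ be the Riesz projection for the part outside this circle. It is real, has finite rank and commutes with $T(s)$. Both bounds follow from the spectral radius formula.
\end{proof}

\begin{proposition}[Stability up to finitely many directions]\label{stab}
There is a finite dimensional real subspace $\mathcal E\subset C_c^\infty(\R^d)$ with the following property. For every sufficiently small $f\in\cH$ there is $b\in\mathcal E$ such that \eqref{veq} has a global solution with $v(0)=f+b$ and
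$$\|v(s)\|_\cH\lesssim e^{-cs}\|f\|_\cH,\qquad s\geq0 .$$
The same statement holds in the subspace of radial functions.
\end{proposition}
\begin{proof}
Since $C_c^\infty$ is dense and $P$ has finite rank, there is a subspace $\mathcal E\subset C_c^\infty$ which $P$ maps bijectively onto the range of $P$. Let $P_{\mathcal E}^{-1}$ denote the inverse map. Define
\begin{align*}
b[v]&=-P_{\mathcal E}^{-1}\Big(Pf+\int_0^\infty T(-s')P\mathcal R(v(s'))\,ds'\Big),\\
(\mathcal Tv)(s)&=T(s)(1-P)(f+b[v])+\int_0^sT(s-s')(1-P)\mathcal R(v(s'))\,ds'\\
&\quad-\int_s^\infty T(s-s')P\mathcal R(v(s'))\,ds' .
\end{align*}
For continuous $v$ put $\|v\|_c=\sup_{s\geq0}e^{cs}\|v(s)\|_\cH$. On the unit ball of this norm, Lemma \ref{dich} and \eqref{Rest} give
$$\|\mathcal Tv\|_c\lesssim\|f\|_\cH+\|v\|_c^2,\qquad\|\mathcal Tv-\mathcal T\tilde v\|_c\lesssim(\|v\|_c+\|\tilde v\|_c)\|v-\tilde v\|_c .$$
So $\mathcal T$ has a fixed point with $\|v\|_c\lesssim\|f\|_\cH$. By the definition of $b=b[v]$, the fixed point equation reads
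$$v(s)=T(s)(f+b)+\int_0^sT(s-s')\mathcal R(v(s'))\,ds' .$$
This is the required solution. The operators $T(s)$, $P$ and $\mathcal R$ preserve spherical symmetry, so the argument also applies in the radial subspace.
\end{proof}

\begin{proof}[Proof of Theorem \ref{red}]
Apply the radial form of Proposition \ref{stab} to $f=\chi(\cdot/N)Q-Q$ with $N$ large, and define $u$ by \eqref{simvar}. Then $u_0=\chi(\cdot/N)Q+b$ is radial and belongs to $C_c^\infty$. By Lemma \ref{reg}, $u$ is a smooth solution on $[0,1)$. The embedding $\cH\subset L^\infty$ gives \eqref{asym}. Since $Q(0)\neq0$, the solution blows up at $t=1$. Finally, by the Sobolev inequality and Fatou's lemma,
$$\|u(t)\|_{\dot H^{s_c}}\gtrsim\|u(t)\|_{L^{d/2}}=\|Q+v(s)\|_{L^{d/2}}\to\infty,$$
because $\langle y\rangle^{-2}\notin L^{d/2}$.
\end{proof}

\section{The limiting equation}

In this section we prove Theorem \ref{zeros}. We write $w=w_\zeta$, so that
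$$w'=-w^2/z,\qquad w''=(w^2+2w^3)/z^2 .$$
For $R\geq2$ let
$$\Omega_+(R)=\Big\{z:\ -\frac\pi8<\arg z<\frac{7\pi}8,\quad\dist\big(z^2,e^{-i\pi/4}[0,\infty)\big)>R^2\Big\},$$
and let $\Omega_-(R)$ be its reflection in the real axis. The domain $\Omega_\pm(R)$ lies in $\{|z|>R\}$ and contains $\{|z|\geq2R,\ 0\leq\pm\arg z\leq\frac{3\pi}4\}$. On both domains $|w|\leq\kappa$, where
$$\kappa=\kappa(\zeta,R):=\frac1{\dist\big(\zeta,\ [\log R,\infty)+i[-\pi,\pi]\big)} .$$
We fix a sufficiently large absolute constant $R_0$ and call $(\zeta,R)$ \emph{admissible} if $R\geq R_0$ and $\kappa(\zeta,R)<1/R_0$. For each $\zeta\in\C$, the pair $(\zeta,R)$ is admissible once $\log R\geq|\zeta|+2R_0$.

\begin{lemma}[Sectorial solutions]\label{sect}
For admissible $(\zeta,R)$, equation \eqref{inner} has holomorphic solutions $W_\pm$ on $\Omega_\pm(R)$ which depend holomorphically on $\zeta$ and satisfy
\begin{equation}\label{Wpm}
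|W_\pm-w|+|z|\,|(W_\pm-w)'|\lesssim\kappa^2|z|^{-2}.
\end{equation}
Any solution which satisfies \eqref{Wasym} as $z\to\infty$ along the ray $\arg z=\pm\frac{3\pi}8$ coincides with $W_\pm$ far out on that ray. In particular, $W_\pm$ does not depend on $R$.
\end{lemma}
\begin{proof}
By reflection it suffices to treat $W_+$. Use $\tau=z^2/2$ as the variable, and write $W=w+\phi$ and $p=\phi_\tau$. Then \eqref{inner} becomes
$$p_\tau+p=G[p]:=-\frac1{2\tau}\Big(p+2w\phi+\phi^2+\frac{w^2+2w^3}{2\tau}\Big).$$
Let $\theta=e^{3\pi i/4}$. In the variable $\tau$, the domain is mapped into itself by $\tau\mapsto r\tau$ for $r\geq1$ and by $\tau\mapsto\tau+r\theta$ for $r\geq0$. We solve
\begin{equation}\label{pint}
p(\tau)=-\theta\int_0^\infty e^{r\theta}G[p](\tau+r\theta)\,dr,\qquad\phi(\tau)=-\tau\int_1^\infty p(r\tau)\,dr
\end{equation}
among holomorphic functions with finite norm $\|p\|=\sup|\tau|^2|p|$. We have $|\phi|\leq\|p\|/|\tau|$ and $|\tau|\geq R^2/2$. Therefore
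$$\|G[0]\|\lesssim\kappa^2,\qquad\|G[p]-G[\tilde p]\|\lesssim\Big(\kappa+\frac{1+\|p\|+\|\tilde p\|}{R^2}\Big)\|p-\tilde p\| .$$
Since $\Re\theta<0$ and $|\tau|\leq(1+r)|\tau+r\theta|$, the first integral operator in \eqref{pint} is bounded in this norm by an absolute constant. So \eqref{pint} defines a contraction of the unit ball. Its fixed point satisfies $\|p\|\lesssim\kappa^2$, which is \eqref{Wpm}. It is a uniform limit of iterates which are holomorphic in $\zeta$.

The ray $\arg z=\frac{3\pi}8$ is the ray $\arg\tau=\frac{3\pi}4$, and it contains both paths of integration. A solution satisfying \eqref{Wasym} on it has $\phi\to0$ and $p=O(|\tau|^{-2})$, so it satisfies \eqref{pint} there. The Lipschitz estimate, applied far enough out on the ray, gives uniqueness.
\end{proof}

\begin{lemma}[The Stokes multiplier]\label{stokes}
There is an entire function $S$ such that, for every admissible $(\zeta,R)$,
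\begin{equation}\label{Sbound}
|S(\zeta)|\lesssim\kappa(\zeta,R)^4e^{2R^2},
\end{equation}
and $S(\zeta)=0$ if and only if $W_+=W_-$ on $[2R,\infty)$.
\end{lemma}
\begin{proof}
In this proof $z\geq2R$ is real. The difference $D=W_+-W_-$ satisfies
\begin{equation}\label{Deq}
D''+zD'+(W_++W_-)D=0,\qquad|D|\lesssim\kappa^2z^{-2}.
\end{equation}
Let $\Lambda=e^{-z^2/2}z^{-1}w^{-2}$. Then $\Lambda'/\Lambda=-z+b$ with $b=(2w-1)/z$, and
$$b_1:=\frac{\Lambda''+z\Lambda'}\Lambda+W_++W_-=b'+b^2+W_++W_--2w=O(z^{-2}).$$
The function $\Lambda Y$ solves the equation in \eqref{Deq} exactly when $(EY')'=-b_1EY$, where $E=e^{z^2/2}\Lambda^2$. As $E'/E=-z+O(z^{-1})$, we have $\int_z^\infty|E|\lesssim|E(z)|/z$. Hence
$$Y(z)=1-\int_z^\infty\frac1{E(r)}\int_r^\infty(b_1EY)(r')\,dr'\,dr$$
is a contraction in the supremum norm. Its solution is holomorphic in $\zeta$ and satisfies $|Y-1|\lesssim z^{-2}$. In particular $|Y-1|\leq\frac12$.

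The Wronskian of $\Lambda Y$ and $D$ equals $c_0e^{-z^2/2}$ for some constant $c_0$, so
$$\Big(\frac D{\Lambda Y}\Big)'=c_0\,e^{z^2/2}z^2w^4Y^{-2}.$$
If $c_0\neq0$, integration gives $D=c_0(1+o(1))(\log z)^{-2}$ as $z\to\infty$. This contradicts \eqref{Deq}. Thus $D=S\Lambda Y$, where
$$S=\lim_{z\to\infty}\frac{D(z)}{\Lambda(z)}=\frac{D(2R)}{\Lambda(2R)Y(2R)} .$$
The first expression shows that $S$ depends only on $\zeta$. The second shows that $S$ is holomorphic in $\zeta$ and obeys \eqref{Sbound}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{zeros}]
We first check that $\cZ$ is the zero set of $S$. If $S(\zeta)=0$, then $W_+$ and $W_-$ join to form one solution on $\{|z|\geq2R,\ |\arg z|\leq\frac{3\pi}4\}$. So $\zeta\in\cZ$, and Cauchy's estimates give the bounds on all derivatives. Conversely, let $W$ be as in Definition \ref{def-Z}. By Lemma \ref{sect} and analytic continuation, $W=W_\pm$ for large $|z|$ in the sector $0\leq\pm\arg z\leq\frac{3\pi}8$. Hence $S(\zeta)=0$.

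Next we show that $S\not\equiv0$. Suppose otherwise, take $R=R_0$, and let $\zeta\to-\infty$ along the real axis. For each such $\zeta$ the joined solution $W$ is defined on the line $\Re z=2R_0$, and $W'$ is bounded there. Integrating $(e^{z^2/2}W')'=-e^{z^2/2}W^2$ gives
$$\int_{\Re z=2R_0}e^{z^2/2}\,\zeta^2W^2\,dz=0 .$$
Here $\kappa\leq1/|\zeta|$, so by \eqref{Wpm} the functions $\zeta^2W^2$ are uniformly bounded on the line and converge pointwise to $1$. The integral therefore tends to $i\sqrt{2\pi}$, a contradiction. Thus $\cZ$ is discrete.

It remains to show that $S$ has infinitely many zeros. We apply \eqref{Sbound} first with $R=R_0$ and then with $\log R=|\zeta|+2R_0$. This gives
\begin{align}
|S(\zeta)|&\lesssim(1+|\zeta|)^{-4}&&\text{for }|\arg(-\zeta)|\leq\tfrac{7\pi}8,\label{S1}\\
|S(\zeta)|&\leq\exp\big(Ce^{2|\zeta|}\big)&&\text{for all }\zeta\in\C.\label{S2}
\end{align}
Suppose that there are only finitely many zeros. Then $S=\Pi e^\Psi$, where $\Pi$ is a nonzero polynomial and $\Psi$ is entire. In the rest of the proof the constants may depend on $\Pi$ and $\Psi$. By \eqref{S2} and Lemma \ref{cx}(ii), $|\Psi(\zeta)|\lesssim e^{4|\zeta|}$.

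By \eqref{S1}, $\Re\Psi$ is bounded above on $|\arg(-\zeta)|<\frac{7\pi}8$. The map $\zeta\mapsto(-\zeta)^{4/7}$ sends this sector onto the right half-plane. So Lemma \ref{cx}(iii) gives
$$|\Psi(\zeta)|\lesssim(1+|\zeta|)^{4/7}\qquad\text{for }|\arg(-\zeta)|\leq\tfrac{3\pi}4 .$$
The remaining sector $|\arg\zeta|\leq\frac\pi4$ has opening $\frac\pi2$. Applying Lemma \ref{cx}(i) there to $(1+\zeta)^{-4/7}\Psi(\zeta)$, we find that the same bound holds in the whole plane. By Liouville's theorem, $\Psi$ is constant. Then $S$ is a nonzero polynomial, which contradicts \eqref{S1}.
\end{proof}

\section{Linear estimates in a sector}

Let $R$ be large and $0\leq\delta\leq R^{-2}$. Eventually $\delta=\sqrt{2/d}$, while $\delta=0$ represents the limiting equation. The constants below depend neither on $R$ nor on $\delta$. We set
$$\sigma=i+\delta z,\qquad\alpha=\frac\sigma i=1-i\delta z,\qquad\beta=\frac{1-i\sigma}2=1-\frac{i\delta z}2,$$
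and we shall invert the two operators
$$\cD=\beta z\,\partial_z,\qquad L=\alpha\,\partial_z+z .$$
For $\delta>0$ we use $z$ and $\sigma$ interchangeably as the variable. Since $1+i\sigma=i\delta z$,
$$\cD=\frac{1+\sigma^2}{2i}\,\partial_\sigma,\qquad L=\frac1{i\delta}\big(\delta^2\sigma\partial_\sigma+1+i\sigma\big).$$

Define $\varphi\in(0,\frac\pi2]$ by $\cos\varphi=R\delta$. Our domain is the closed set
$$\Sigma=\{\sigma:|\arg\sigma|\leq\varphi\}\cup\{\sigma=0\}\quad\text{if }\delta>0,\qquad\Sigma=\{z:\Re z\geq R\}\quad\text{if }\delta=0 .$$
We write $\cO(\Sigma)$ for the functions which are continuous on $\Sigma$ and holomorphic in its interior, and $\|\cdot\|_\infty$ for the supremum over $\Sigma$. The basic weight is
$$g=\frac{(1+\sigma)^2}{\beta z}=\begin{cases}2i\delta(1+\sigma)^2/(1+\sigma^2),&\delta>0,\\ 2i/z,&\delta=0.\end{cases}$$
For $\delta>0$ we have $|g(\bar\sigma)|=|g(\sigma)|$. On $\Sigma$ we also have $|1+\sigma|\sim1+|\sigma|$ and
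\begin{equation}\label{geom}
|\sigma\pm i|\geq R\delta\max(1,|\sigma|),
\end{equation}
and the larger of $|\sigma\pm i|$ is comparable to $1+|\sigma|$. It follows that
\begin{equation}\label{gbound}
\delta+\frac{1+|\beta|}{|z|}\lesssim|g|\lesssim\frac1R\qquad\text{on }\Sigma .
\end{equation}
This is also clear for $\delta=0$.

We invert $\cD$ by
$$\cI f=2i\int_0^\sigma\frac{f(\sigma')}{1+\sigma'^2}\,d\sigma'\quad\text{if }\delta>0,\qquad\cI f=-\int_1^\infty f(rz)\,\frac{dr}r\quad\text{if }\delta=0 .$$

\begin{lemma}[Integration]\label{int}
If $f\in\cO(\Sigma)$ and $f/g^2$ is bounded, then $\cI f\in\cO(\Sigma)$, $\cD\cI f=f$ and
$$\|\cI f/g^2\|_\infty\lesssim\|f/g^2\|_\infty .$$
\end{lemma}
\begin{proof}
Only the bound for $\delta>0$ needs proof. Assume $|f|\leq|g|^2$. By symmetry we may take $\Im\sigma\geq0$. Let $t=|\sigma|$. We integrate along $[0,t]$ and then along the circle of radius $t$. The segment contributes $O(\delta^2)$, which is $O(|g(\sigma)|^2)$ by \eqref{gbound}. On the arc, $|te^{i\theta}-i|\sim|t-1|+t(\frac\pi2-\theta)$ and $|te^{i\theta}+i|\sim1+t$. So the arc contributes at most a constant times
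$$\int_0^{\arg\sigma}\frac{\delta^2(1+t)\,t\,d\theta}{\big(|t-1|+t(\frac\pi2-\theta)\big)^3}\lesssim\frac{\delta^2(1+t)}{|\sigma-i|^2}\lesssim|g(\sigma)|^2 .$$
This proves the lemma.
\end{proof}

The equation $L\eta=f$ has one solvability condition, which expresses the absence of the oscillating tail. We restore solvability by adding a multiple of
$$\psi=g\,\Theta,\qquad\Theta=e^{R^2-R\vartheta z},\qquad\vartheta=ie^{-i\varphi}=\sqrt{1-R^2\delta^2}+iR\delta .$$
For $\delta>0$ we have $\Re(\vartheta z)=R+\delta^{-1}|\sigma|\sin(\varphi-\arg\sigma)\geq R$ on $\Sigma$. Thus $|\Theta|\leq1$ on $\Sigma$, and the same holds for $\delta=0$.

\begin{lemma}[Main linear estimate]\label{lin}
Let $f\in\cO(\Sigma)$ with $f/g$ bounded. There is a unique pair $(\eta,\lambda)\in\cO(\Sigma)\times\C$ such that $z\eta/g$ is bounded and
$$L\eta=f+\lambda\psi .$$
It depends linearly on $f$, and
$$|\lambda|\lesssim\|f/g\|_\infty,\qquad\|z\eta/g\|_\infty\lesssim R\,\|f/g\|_\infty .$$
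\end{lemma}
\begin{proof}
We may assume $|f|\leq|g|$. An integrating factor for $L$ is $M=\sigma^{1/\delta^2}e^{i\sigma/\delta^2}$ if $\delta>0$, and $M=e^{z^2/2}$ if $\delta=0$. Write $\tilde f=f+\lambda\psi$, with $\lambda$ to be chosen, and define
\begin{align}
\eta(\sigma)&=\frac i{\delta M(\sigma)}\int_0^\sigma M\tilde f\,\frac{d\sigma'}{\sigma'}=\frac i\delta\int_0^1r^{\delta^{-2}-1}e^{i(r-1)\sigma/\delta^2}\tilde f(r\sigma)\,dr&&\text{if }\delta>0,\label{eta1}\\
\eta(z)&=\frac1{M(z)}\int_{\Re z-i\infty}^zM\tilde f\,dz'&&\text{if }\delta=0.\label{eta0}
\end{align}
In both cases $\eta\in\cO(\Sigma)$ and $L\eta=\tilde f$. We estimate $\eta$ on the boundary first.

\emph{The upper ray.} For $\delta>0$ we parametrize it by $\sigma=(1+\delta\xi)e^{i\varphi}/\sin\varphi$ with $\xi>-1/\delta$. Equivalently,
$$\vartheta z=R+i\,\frac{\xi+\delta R^2}{\sin\varphi} .$$
For $\delta=0$ this formula, with $\xi\in\R$, parametrizes the whole boundary, and we treat both cases together. Along this curve,
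\begin{equation}\label{ray}
|\Theta|=1,\qquad|z|\sim R+|\xi|,\qquad|g|\sim\frac{1+\delta|\xi|}{R+|\xi|} .
\end{equation}
The last quotient is nonincreasing in $|\xi|$, because $R\delta\leq1$. The factor $\Theta$ cancels the oscillation of $M$. Indeed, $M\Theta$ is a constant multiple of
$$\varrho(\xi)=\big((1+\delta\xi)e^{-\delta\xi}\big)^{1/\delta^2},$$
where $\varrho=e^{-\xi^2/2}$ if $\delta=0$. Put $d\mu=\varrho\,d\xi/(1+\delta\xi)$. Then $\xi\,d\mu=-d\varrho$, and
\begin{equation}\label{etaray}
\eta(\xi)=\frac{i\Theta(\xi)}{\varrho(\xi)}\int_{\xi'<\xi}\Theta^{-1}\tilde f\,d\mu(\xi').
\end{equation}

The density of $\mu$ equals $1$ at the origin and has logarithmic derivative $-(\xi+\delta)/(1+\delta\xi)$. Hence it is $O(e^{-|\xi|})$. As $R\to\infty$ with $\xi$ fixed, this density tends to $e^{-\xi^2/2}$ and $Rg\to2i$, uniformly in $\delta\leq R^{-2}$. Since $Rg$ is bounded, $R\int g\,d\mu\to2i\sqrt{2\pi}$. For large $R$ we may therefore define
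$$\lambda=-\int\Theta^{-1}f\,d\mu\Big/\int g\,d\mu,$$
and then $|\lambda|\lesssim1$ and $|\tilde f|\lesssim|g|$.

With this choice $\int\Theta^{-1}\tilde f\,d\mu=0$. So when $\xi\geq0$ we may integrate over $\xi'>\xi$ in \eqref{etaray}, at the cost of a sign. For either sign of $\xi$ we are now integrating over a tail on which $|\xi'|\geq|\xi|$. The identity $\xi\,d\mu=-d\varrho$ shows that this tail has measure at most $\varrho(\xi)/|\xi|$. For $|\xi|\leq1$ its measure is $O(1)$ and $\varrho(\xi)\sim1$. By \eqref{ray} we conclude that
$$|\eta|\lesssim\frac{|g|}{1+|\xi|}\lesssim\frac{R|g|}{|z|} .$$

\emph{The lower ray, for $\delta>0$.} Here $\sigma=te^{-i\varphi}$ with $t\geq0$, and
$$|z|\sim\frac{1+t}\delta,\qquad|g|\sim\frac{\delta(1+t)}{|t-1|+R\delta} .$$
For $0\leq r\leq1$ it follows that
$$|g(r\sigma)|\lesssim\Big(1+\frac{(1-r)t}{R\delta}\Big)|g(\sigma)|\leq\Big(1+\frac{(1-r)t}{\delta^2}\Big)|g(\sigma)| .$$
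The kernel in \eqref{eta1} has modulus at most $\exp\big(-(1-r)(1+t)/(2\delta^2)\big)$. Therefore
$$|\eta|\lesssim\frac{|g|}\delta\cdot\frac{\delta^2}{1+t}\sim\frac{|g|}{|z|} .$$

\emph{The interior.} If $\delta>0$, then \eqref{eta1} shows that $z\eta/g$ grows at most exponentially, and $\Sigma$ has opening $2\varphi<\pi$. If $\delta=0$, then by Cauchy's theorem $\int M\tilde f\,dz=0$ on every vertical line in $\Sigma$. In \eqref{eta0} we may thus integrate over the vertical half-line leading away from the real axis. This shows that $\eta$ is bounded, so $z\eta/g$ grows at most polynomially. In both cases Lemma \ref{cx}(i) gives $\|z\eta/g\|_\infty\lesssim R$.

\emph{Uniqueness.} Suppose that $L\eta=\lambda\psi$ and $z\eta/g$ is bounded. Then $M\eta\to0$ at both ends of the curve parametrized by $\xi$. Integrating along it gives $\lambda\int g\,d\mu=0$, so $\lambda=0$. Then $M\eta$ is constant, and hence zero.
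\end{proof}

\section{The self-similar solutions}

We now prove Theorem \ref{exist}, keeping the notation of Section 5. If $\delta=\sqrt{2/d}$, $\sigma=|y|^2/(2d)$, $Q(y)=q(\sigma)$ and $\omega+V(y)=-\Phi(\sigma)$, then the differential equations for $Q$ and $V$ become
\begin{align}
\delta^2\sigma q_{\sigma\sigma}+(1+i\sigma)q_\sigma+(i+\Phi)q&=0,\label{P1}\\
\delta^2\sigma\Phi_{\sigma\sigma}+\Phi_\sigma&=|q|^2.\label{P2}
\end{align}
With $\Phi=2iW$, the first equation reads $\alpha q_{zz}+zq_z+(1+2W)q=0$.

For $\delta>0$ and $f\in\cO(\Sigma)$ we write $f^*(\sigma)=\overline{f(\bar\sigma)}$. Note that
\begin{equation}\label{star}
\beta+\beta^*=1,\qquad(\cD f)^*=-\cD(f^*),\qquad(\cI f)^*=-\cI(f^*).
\end{equation}
We look for $W,n,\eta\in\cO(\Sigma)$ and $\lambda\in\C$ such that
\begin{equation}\label{sys}
\left\{\begin{aligned}
\cD W&=-(1+h)n,\\
\cD n&=-\big(2W+\beta\eta-(\beta\eta)^*\big)n,\\
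L\eta&=f+\lambda\psi,
\end{aligned}\right.
\end{equation}
where
\begin{equation}\label{Ahf}
A=1+2W+\eta,\qquad h=i\delta\Big(\frac Az-\Big(\frac Az\Big)^*\Big),\qquad f=\frac\alpha{\beta z}\big(\beta A(A+1)+2(1+h)n\big).
\end{equation}
For $\delta>0$ we require $W^*=-W$ and $n^*=n$. For $\delta=0$ there is no such requirement, and all starred terms are omitted.

The system is built on the following identity. If $zq_z=-Aq$ and the first equation of \eqref{sys} holds, then
\begin{equation}\label{key}
z\big(\alpha q_{zz}+zq_z+(1+2W)q\big)=\Big(\frac{\alpha A(A+1)}z-\alpha A_z-z\eta\Big)q=(f-L\eta)q .
\end{equation}

\begin{lemma}[Recovering a profile]\label{rec}
Let $\delta=\sqrt{2/d}$. Suppose that \eqref{sys} holds with $\lambda=0$, that $W,n,\eta,\beta\eta$ are bounded on $\Sigma$, and that $n>0$ at $\sigma=0$. Then there is a profile $(Q,\omega)$ with $Q(0)>0$ and
\begin{equation}\label{origin}
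Q(0)^2=4(1-2\delta^2)\,n|_{\sigma=0},\qquad\omega+V(0)=-2iW|_{\sigma=0}.
\end{equation}
\end{lemma}
\begin{proof}
In this proof the variable is $\sigma$, and the constants may depend on $d$ and on the solution. Let $\Phi=2iW$, which is real for real $\sigma$, and let
$$q(\sigma)=\big(4(1-2\delta^2)n(0)\big)^{1/2}\exp\Big(-\int_0^\sigma\frac{A(\sigma')}{\sigma'-i}\,d\sigma'\Big).$$
Then $zq_z=-Aq$, so \eqref{key} gives \eqref{P1}. The function $p=(1+i\sigma)q$ satisfies $\cD p=-\beta(2W+\eta)p$. By \eqref{star}, the product $pp^*$ satisfies the same linear equation as $n$. Comparing the values at $0$, we get
\begin{equation}\label{density}
(1+\sigma^2)qq^*=4(1-2\delta^2)n .
\end{equation}

Now let $\sigma>0$, and put $\rho=|q|^2$ and $j=\Im(\bar qq_\sigma)$. Since $A/z=-\delta q_\sigma/q$, we have $h=2\delta^2j/\rho$. So \eqref{density} and the first equation of \eqref{sys} give
\begin{equation}\label{ampere}
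\Phi_\sigma=\frac{4(1+h)n}{1+\sigma^2}=\frac{\rho+2\delta^2j}{1-2\delta^2} .
\end{equation}
Multiplying \eqref{P1} by $\bar q$ and taking imaginary parts, we obtain the continuity equation
$$\delta^2\sigma j_\sigma+j+\tfrac12\sigma\rho_\sigma+\rho=0 .$$
Hence $(\delta^2\sigma\partial_\sigma+1)(\rho+2\delta^2j)=(1-2\delta^2)\rho$. With \eqref{ampere}, this is \eqref{P2}.

It remains to check decay and regularity. On the positive axis the equation for $n$ gives $|\partial_\sigma\log n|\lesssim(1+\sigma^2)^{-1}$. Thus $n\sim1$ and $|q|\sim(1+\sigma)^{-1}$ there. The functions $q_\sigma/q=-A/(\sigma-i)$ and $\Phi_\sigma=4(1+h)n/(1+\sigma^2)$ are holomorphic in the sector, and they are $O(|\sigma|^{-1})$ and $O(|\sigma|^{-2})$ respectively. So $\Phi$ has a real limit $\Phi(\infty)$, and Cauchy's estimates give
$$|\partial_\sigma^lq|+|\partial_\sigma^l(\Phi-\Phi(\infty))|\lesssim_l\sigma^{-1-l},\qquad\sigma\geq1,\quad l\geq0 .$$
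Set $\omega=-\Phi(\infty)$, $Q(y)=q(|y|^2/2d)$ and $V(y)=\Phi(\infty)-\Phi(|y|^2/2d)$. The functions $Q$ and $V$ belong to $C^1(\R^d)$. They satisfy the first equation in \eqref{prof} and $-\Delta V=|Q|^2$ away from the origin, and hence in the sense of distributions on $\R^d$. By elliptic regularity they are smooth, so \eqref{symb} holds. Finally, $V-\Gamma*|Q|^2$ is harmonic and tends to zero at infinity, so it vanishes.
\end{proof}

From now on we fix $\zeta_*\in\cZ$, let $|\zeta-\zeta_*|<2$, and take $R$ sufficiently large depending on $\zeta_*$. If $h$ and $\eta$ are dropped, the first two equations of \eqref{sys} become
\begin{equation}\label{outer}
\cD W_0=-n_0,\qquad\cD n_0=-2W_0n_0 .
\end{equation}
For $\delta=0$ we take $W_0=w_\zeta$ and $n_0=w_\zeta^2$. For $\delta>0$ we take
\begin{equation}\label{W0}
W_0=\nu\cot\Big(\nu\Big(\log\frac z\beta-\zeta\Big)\Big),\qquad n_0=W_0^2+\nu^2,\qquad\nu=\frac\pi{2(\log(2/\delta)-\Re\zeta)} .
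\end{equation}
These functions solve \eqref{outer} because $\cD\log(z/\beta)=1$. The value of $\nu$ is dictated by the symmetry requirement. Indeed, $\log(z/\beta)=\log(2/\delta)-\frac{i\pi}2+2i\arctan\sigma$, and therefore
\begin{equation}\label{tanh}
W_0=-i\nu\tanh X,\qquad n_0=\frac{\nu^2}{\cosh^2X},\qquad X=\nu\Big(2\arctan\sigma-\frac\pi2-\Im\zeta\Big).
\end{equation}
In particular $W_0^*=-W_0$ and $n_0^*=n_0$. Also $n_0>0$ on the real axis, which by \eqref{density} is the sign needed for the defocusing equation.

We claim that $W_0,n_0\in\cO(\Sigma)$ and
\begin{equation}\label{small}
\|W_0\|_\infty^2+\|n_0\|_\infty\lesssim(\log R)^{-2}.
\end{equation}
This is clear for $\delta=0$. For $\delta>0$ it suffices to consider $\Im\sigma\geq0$. There $R\leq|z/\beta|\leq2/\delta$, where the lower bound comes from \eqref{geom}. So the argument $Z$ of the cotangent in \eqref{W0} satisfies $\frac12\nu\log R\leq\Re Z\leq\frac\pi2$. Hence $|\sin Z|\geq\sin\Re Z\gtrsim\nu\log R$. The claim follows since $n_0=\nu^2/\sin^2Z$ and $\nu\lesssim1/\log R$.

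We write $W=W_0+W_1$ and $n=n_0+n_1$. Let $\mathcal B_\delta$ be the set of triples $(W_1,n_1,\eta)\in\cO(\Sigma)^3$ such that
$$\|(W_1,n_1,\eta)\|:=\|W_1/g^2\|_\infty+\|n_1/g^2\|_\infty+\|z\eta/g\|_\infty\leq R^{3/2},$$
and such that $W_1^*=-W_1$ and $n_1^*=n_1$ if $\delta>0$. Define $\mathcal F(W_1,n_1,\eta)=(\tilde W_1,\tilde n_1,\tilde\eta)$ by
\begin{align*}
\tilde n_1&=-\cI\big[2(Wn-W_0n_0)+(\beta\eta-(\beta\eta)^*)n\big],\\
\tilde W_1&=-\cI\big[\tilde n_1+hn\big],\\
L\tilde\eta&=f+\lambda\psi .
\end{align*}
Here $h$ and $f$ are given by \eqref{Ahf}, and $(\tilde\eta,\lambda)$ by Lemma \ref{lin}. A fixed point of $\mathcal F$ solves \eqref{sys}.

\begin{proposition}[Solution with a multiplier]\label{fix}
For $0\leq\delta\leq R^{-2}$ and $|\zeta-\zeta_*|<2$, the map $\mathcal F$ has a unique fixed point in $\mathcal B_\delta$. Its multiplier $\lambda=\lambda_\delta(\zeta)$ is $O(1)$ and is continuous in $\zeta$. The function $\lambda_0$ is holomorphic.
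\end{proposition}
\begin{proof}
When $\delta>0$ we have $h^*=h$, so $\mathcal F$ preserves the symmetry conditions by \eqref{star}. By \eqref{gbound},
\begin{equation}\label{point}
|W_1|+|n_1|+|\eta|+|\beta\eta|\lesssim|g|^2\,\|(W_1,n_1,\eta)\| .
\end{equation}
The starred functions obey the same bound, since $|g|$ is symmetric. On $\mathcal B_\delta$ the right side of \eqref{point} is $O(R^{-1/2})$. Using \eqref{gbound} and \eqref{small}, we find that on $\mathcal B_\delta$
$$|W|+|n|+|\eta|+|\beta\eta|\lesssim\frac1{\log R},\qquad|A|\lesssim1,\qquad|h|\lesssim|g|^2 .$$
Moreover,
$$\frac fg=\frac{\alpha\beta}{(1+\sigma)^2}\,A(A+1)+\frac{2\alpha}{(1+\sigma)^2}\,(1+h)n,$$
and both fractions on the right are bounded. Lemmas \ref{int} and \ref{lin} now give $|\lambda|\lesssim1$ and $\|\mathcal F(0)\|\lesssim R$.

Consider two points of $\mathcal B_\delta$ at distance $\varepsilon$. By \eqref{point}, the corresponding values of $W$, $n$, $\beta\eta$ and $A$ differ by $O(\varepsilon|g|^2)$, and those of $h$ differ by $O(\varepsilon|g|^4)$. So the integrands defining $\tilde n_1$ differ by $O(\varepsilon|g|^2/\log R)$. The values of $hn/g^2$ and of $f/g$ differ by $O(\varepsilon R^{-2})$. By Lemmas \ref{int} and \ref{lin}, the distance between the two images is
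$$O\Big(\frac\varepsilon{\log R}+R\cdot\frac\varepsilon{R^2}\Big).$$
For large $R$, the map $\mathcal F$ is therefore a contraction of $\mathcal B_\delta$ into itself, uniformly in $\zeta$.

The functions $W_0$ and $n_0$ depend continuously on $\zeta$ in the supremum norm. Hence the fixed point and its multiplier are continuous in $\zeta$. For $\delta=0$ the dependence of $W_0$ and $n_0$ is holomorphic, and $\mathcal F$ contains no conjugation. So the iterates $\mathcal F^l(0)$ and their multipliers are holomorphic in $\zeta$, and so are their uniform limits.
\end{proof}

When $\delta=0$, every solution of \eqref{sys} with $(W_1,n_1,\eta)\in\mathcal B_0$ is this fixed point, and its multiplier is $\lambda_0(\zeta)$. Indeed, the decay of $W_1$ and $n_1$ fixes the constants of integration, and $(\eta,\lambda)$ is determined by the uniqueness in Lemma \ref{lin}. We use this observation in the next two lemmas.

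\begin{lemma}[Zeros of the limiting multiplier]\label{l0}
If $\lambda_0(\zeta)=0$, then $\zeta\in\cZ$. Moreover, $\lambda_0(\zeta_*)=0$.
\end{lemma}
\begin{proof}
Let $\delta=0$ and put $q=n/z$. The first two equations of \eqref{sys} say exactly that $q=-W'$ and $zq'=-Aq$. If $\lambda_0(\zeta)=0$, then \eqref{key} gives
$$(W''+zW'+W^2)'=-\big(q''+zq'+(1+2W)q\big)=0 .$$
The terms $W''=An/z^2$, $zW'=-n$ and $W^2$ all tend to zero as $z\to+\infty$. So $W$ solves \eqref{inner}. Since $W-w_\zeta=W_1$ and $z(W-w_\zeta)'=-n_1$, the bounds \eqref{Wasym} hold. Thus $\zeta\in\cZ$.

Conversely, let $W$ be the solution of \eqref{inner} associated with $\zeta_*$, and write $w=w_{\zeta_*}$. Put $q=-W'$, $n=zq$ and $\eta=q''/q$. By Theorem \ref{zeros}, in some right half-plane we have
$$q=\frac{w^2}z+O(|z|^{-3}),\qquad q''=O\big(|w|^2|z|^{-3}\big).$$
Here and below the constants depend on $\zeta_*$ but not on $R$. Hence $q\neq0$ on $\Sigma$ for large $R$, and $W_1$, $n_1$ and $\eta$ are all $O(|z|^{-2})$. So $(W_1,n_1,\eta)\in\mathcal B_0$ if $R$ is large. Differentiating \eqref{inner} gives $q''+zq'+(1+2W)q=0$, which means $zq'=-Aq$. Then \eqref{key} gives $L\eta=f$. Thus \eqref{sys} holds with $\lambda=0$, and $\lambda_0(\zeta_*)=0$.
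\end{proof}

This was the last condition on $R$, which we now fix.

\begin{lemma}[Passage to the limit]\label{conv}
As $\delta\to0$, we have $\lambda_\delta\to\lambda_0$ uniformly on $|\zeta-\zeta_*|\leq1$.
\end{lemma}
\begin{proof}
Let $\delta_l\to0$ and $\zeta_l\to\zeta$, with $\delta_l>0$ and $|\zeta_l-\zeta_*|\leq1$. It suffices to show that $\lambda_{\delta_l}(\zeta_l)\to\lambda_0(\zeta)$ along a subsequence.

We use the variable $z$. Each compact subset of $\{\Re z>R\}$ lies in the interior of $\Sigma$ for large $l$. On such a set we have, uniformly,
$$\alpha,\beta\to1,\qquad g\to\frac{2i}z,\qquad\Theta\to e^{R^2-Rz},\qquad W_0\to w_\zeta,\qquad n_0\to w_\zeta^2 .$$
The last two limits hold because $\nu\to0$ in \eqref{W0}. By Montel's theorem we may pass to a subsequence along which the fixed points converge locally uniformly and the multipliers converge. The limit satisfies the bound which defines $\mathcal B_0$.

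The starred terms disappear in the limit. Indeed, $|h|\lesssim\delta$ on $\Sigma$. Also, if $z$ stays in a compact set, then $\bar\sigma\to-i$, and the norm of $\eta$ gives
$$|(\beta\eta)^*(\sigma)|=|(\beta\eta)(\bar\sigma)|\leq R^{3/2}\,\frac{\delta^2|1+\bar\sigma|^2}{|\bar\sigma-i|^2}\to0 .$$
So the limit solves \eqref{sys} with $\delta=0$ in $\Re z>R$. The equations bound its derivatives on bounded sets, so it extends continuously to $\Re z\geq R$. It therefore belongs to $\mathcal B_0$, and its multiplier is $\lambda_0(\zeta)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exist}]
By Theorem \ref{zeros}, there are $J$ disjoint closed discs of radius at most $1$, each meeting $\cZ$ exactly at its center. Let $\mathbb D$ be one of them, with center $\zeta_*$, and fix $R$ as above.

By Proposition \ref{fix} and Lemma \ref{l0}, the function $\lambda_0$ is holomorphic near $\mathbb D$, vanishes at $\zeta_*$, and has no zero on $\partial\mathbb D$. So its winding number on $\partial\mathbb D$ is positive. By Lemma \ref{conv}, the continuous function $\lambda_\delta$ has the same winding number for all sufficiently small $\delta>0$. It therefore vanishes at some $\zeta\in\mathbb D$.

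Take $\delta=\sqrt{2/d}$ with $d$ large. For this $\zeta$, Proposition \ref{fix} provides a solution of \eqref{sys} with $\lambda=0$ for which $W,n,\eta,\beta\eta$ are bounded. The functions $W_1$ and $n_1$ lie in the range of $\cI$, so they vanish at $\sigma=0$. By \eqref{tanh},
\begin{equation}\label{data}
W|_{\sigma=0}=i\nu\tanh\big(\nu(\tfrac\pi2+\Im\zeta)\big),\qquad n|_{\sigma=0}=\frac{\nu^2}{\cosh^2\big(\nu(\frac\pi2+\Im\zeta)\big)}>0 .
\end{equation}
Lemma \ref{rec} now produces a profile $(Q,\omega)$.

By \eqref{origin}, the profile determines the two numbers in \eqref{data}. They determine $\nu^2=(n-W^2)|_{\sigma=0}$, hence $\Re\zeta$, and then $\Im\zeta$. So different discs give different profiles. Finally, $\nu\log d\to\pi$ by \eqref{W0}, and then \eqref{origin} and \eqref{data} give $Q(0)\log d\to2\pi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Combine Theorem \ref{exist}, for $J=1$, with Theorem \ref{red}.
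\end{proof}

\begin{thebibliography}{99}

\bibitem{BCGS} K. Buck, A. Carballeira, J. G\'omez-Serrano and J. Shi, Blow-up for energy supercritical defocusing nonlinear Schr\"odinger equations in dimensions three, four and five, arXiv:2609.23685.

\bibitem{CDHPP} R. Combescot, T. Dombre, V. Hakim, Y. Pomeau and A. Pumir, Shape selection of Saffman--Taylor fingers, Phys. Rev. Lett. 56 (1986), 2036--2039.

\bibitem{EN} K.-J. Engel and R. Nagel, One-Parameter Semigroups for Linear Evolution Equations, Graduate Texts in Mathematics 194, Springer, 2000.

\bibitem{GV} J. Ginibre and G. Velo, Scattering theory in the energy space for a class of Hartree equations, Contemp. Math. 263 (2000), 29--60.

\bibitem{KS} M. D. Kruskal and H. Segur, Asymptotics beyond all orders in a model of crystal growth, Stud. Appl. Math. 85 (1991), 129--181.

\bibitem{Li} Z. Li, On stability of self-similar blowup for mass supercritical NLS, arXiv:2304.02078.

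\bibitem{MMRZ} Z. Ma, C. Miao, M. Rosenzweig and J. Zheng, Global well-posedness and scattering for mass-critical Hartree equation, arXiv:2609.28454.

\bibitem{MRRS} F. Merle, P. Rapha\"el, I. Rodnianski and J. Szeftel, On blow up for the energy super critical defocusing nonlinear Schr\"odinger equations, Invent. Math. 227 (2022), 247--413.

\bibitem{MXZ2} C. Miao, G. Xu and L. Zhao, Global well-posedness and scattering for the energy-critical, defocusing Hartree equation for radial data, J. Funct. Anal. 253 (2007), 605--627.

\bibitem{MXZ1} C. Miao, G. Xu and L. Zhao, The Cauchy problem of the Hartree equation, J. Partial Differential Equations 21 (2008), 22--44.

\bibitem{MXZ} C. Miao, G. Xu and L. Zhao, Global well-posedness and scattering for the mass-critical Hartree equation with radial data, J. Math. Pures Appl. 91 (2009), 49--79; arXiv:0801.3925.

\bibitem{MXZ3} C. Miao, G. Xu and L. Zhao, Global well-posedness and scattering for the energy-critical, defocusing Hartree equation in $\R^{1+n}$, Comm. Partial Differential Equations 36 (2011), 729--776.

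\bibitem{Nak} K. Nakanishi, Energy scattering for Hartree equations, Math. Res. Lett. 6 (1999), 107--118.

\bibitem{OAI} OpenAI, Stable self-similar blowup for a supercritical defocusing Schr\"odinger equation on the torus, preprint, 2026, \texttt{github.com/openai/math}.

\bibitem{SWZ} F. Shao, D. Wei and Z. Zhang, On blow-up for the supercritical defocusing nonlinear scalar wave equation, arXiv:2610.19757.

\bibitem{Tao} T. Tao, Finite time blowup for a supercritical defocusing nonlinear Schr\"odinger system, Anal. PDE 11 (2018), 383--438.

\bibitem{Tit} E. C. Titchmarsh, The Theory of Functions, 2nd ed., Oxford University Press, 1939.

\end{thebibliography}

\end{document}
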